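\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\D}{\mathcal D}
\newcommand{\C}{\mathcal C}
\newcommand{\G}{\mathcal G}
\newcommand{\F}{\mathcal F}

\title{Restricted-Digit Differences of Primes\\ without an Admissibility Hypothesis}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\C_k$ consist of the integers written with $k$ digits from a fixed set
$\D$ in base $b$. Han, Rahimi and Yang found an asymptotic formula for
three-term progressions of primes with common difference in $\C_k$, assuming
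that $\D$ is non-resonant and that the Fourier transform of $\C_k$ obeys a
strong $\ell^1$ bound. We give a short proof that dispenses with the second
assumption. The formula, and its analogue for prime pairs, therefore hold in
every base and for every non-resonant set of at least two digits.
\end{abstract}

\tableofcontents

\section{Introduction}

The circle method counts three-term arithmetic progressions of primes, as van
der Corput showed \cite{vdC}, and the answer is the product of local densities
predicted by the Hardy--Littlewood heuristic. The problem is harder when the
common difference must lie in a sparse set. This paper concerns sets defined by
restricting digits.

Let $b\ge2$, let $\D\subset\{0,\dots,b-1\}$ have $r\ge2$ elements, and write
\[
 X:=b^k,\qquad
 \C_k:=\Bigl\{\sum_{0\le j<k}a_jb^j:\ a_j\in\D\Bigr\},\qquad
 e(t):=e^{2\pi it}.
\]
Following \cite{HRY}, call $\D$ \emph{non-resonant} if, for each prime
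$p\nmid b$, two of its elements are incongruent modulo $p$.

Maynard \cite{MayInv,May} counted the primes lying in such sets by means of
$\ell^1$ estimates for their Fourier transforms, which require many digits to
be allowed. Some additive problems can be handled with only two digits.
Cumberbatch \cite{Cum} bounded the number of exceptions to Goldbach's
conjecture in $\C_k$, and Green \cite{Green} solved Waring's problem with
restricted-digit variables. For sets of positive density, progressions with
restricted-digit difference were studied by ergodic methods by Kra and Shalom
\cite{KS} and by Burgin, Fragkos, Lacey, Mena and Reguera \cite{BFLMR}.

Han, Rahimi and Yang \cite{HRY} considered the prime counts
\begin{align*}
 T_k^{(2)}&:=\sum_{n\in\C_k}\ \sum_{1\le m<X-n}\Lambda(m)\Lambda(m+n),\\
 T_k^{(3)}&:=\sum_{n\in\C_k}\ \sum_{1\le m<X-2n}\Lambda(m)\Lambda(m+n)\Lambda(m+2n).
\end{align*}
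They evaluated both for non-resonant $\D$ under a further hypothesis,
\emph{$\alpha$-admissibility}, with $\alpha<2/5$ for pairs and $\alpha<1/6$ for
progressions. This is a localized $\ell^1$ estimate of Maynard's type, and it
forces $r\ge b^{1-\alpha}$. When one digit is missing, they verify it for
$b\ge202$ and $b\ge95{,}313{,}426$ respectively. We prove the same formulae
without this hypothesis.

Let $c_q$ be the Ramanujan sum, and let $\nu_p(a)$ be the number of distinct
residues of $0,a,2a$ modulo $p$. Put $\gamma_2:=2$ and
$\gamma_p:=1-(p-1)^{-2}$ for odd primes $p$. The local factors are
\begin{equation}\label{eq:local}
 \mathfrak S_b^{(2)}(a):=\sum_{d\mid b}\frac{\mu(d)^2}{\phi(d)^2}c_d(a),
 \qquad
 \mathfrak S_b^{(3)}(a):=\prod_{p\mid b}\frac{p^2(p-\nu_p(a))}{(p-1)^3}
 \prod_{p\nmid b}\gamma_p,
\end{equation}
and $\overline{\mathfrak S}^{(j)}_{b,\D}$ denotes the mean of
$\mathfrak S_b^{(j)}(a)$ over $a\in\D$. Let $Z:=\sum_{j\ge1}a_jb^{-j}$, where
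the $a_j$ are independent and uniform in $\D$, and put
\[
 \kappa_{b,\D}:=\E(1-2Z)_+
 =\lim_{k\to\infty}\frac1{|\C_k|}\sum_{n\in\C_k}\Bigl(1-\frac{2n}{b^k}\Bigr)_+.
\]
These constants agree with those of \cite{HRY}.

\begin{theorem}[Prime pairs]\label{thm:two}
If $\D$ is non-resonant, then for each $A>0$,
\[
 T_k^{(2)}=\Bigl(1-\frac{\sum_{a\in\D}a}{(b-1)r}\Bigr)
 \overline{\mathfrak S}^{(2)}_{b,\D}\,X|\C_k|
 +O_{b,\D,A}\bigl(X|\C_k|(\log X)^{-A}\bigr).
\]
The leading constant is positive exactly when $b$ is odd or some digit in $\D$
is even.
\end{theorem}

The next statement contains the main theorem of \cite{HRY}.

\begin{theorem}[Three-term progressions]\label{thm:three}
If $\D$ is non-resonant, then for each $A>0$,
\[
 T_k^{(3)}=\kappa_{b,\D}\,\overline{\mathfrak S}^{(3)}_{b,\D}\,X|\C_k|
 +O_{b,\D,A}\bigl(X|\C_k|(\log X)^{-A}\bigr).
\]
The leading constant is positive exactly when $\min\D<(b-1)/2$ and some digit
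in $\D$ is divisible by $\gcd(b,6)$.
\end{theorem}

Proper prime powers and the difference $n=0$ contribute only
$O((X^{1/2}|\C_k|+X)(\log X)^3)$ to $T_k^{(3)}$. So, for example, there are
$\gg20^k/k^3$ three-term progressions of primes below $10^k$ whose common
difference has only the decimal digits $1$ and $2$.

The proof in \cite{HRY} bounds a three-frequency prime kernel pointwise, by a
Diophantine three-point lemma, and sums this bound against the digit transform.
The major arcs then require a second arc decomposition and a decoupling lemma.
We need none of these steps. We show instead that $\Lambda$ can be replaced by
a short Ramanujan series, for which the count is a geometric sum. To do so, we
separate the digits of $n$ in even and odd positions. The Cauchy--Schwarz
inequality then leads to Fourier sums whose weights have bounded total mass, by
Parseval's identity. Against such weights, H\"older's inequality lets us raise
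the digit transform to as high a power as we like, and high moments are small
for every digit set.

Several ingredients come from earlier work. Cumberbatch \cite{Cum} combines
high moments with H\"older's inequality in the binary Goldbach problem. Lemma
\ref{lem:digit} is a weighted and shifted form of that device, and its use of
the first and last digits parallels Maynard's hybrid estimate \cite{May}. Green
\cite{Green} separates even and odd positions before applying Cauchy--Schwarz
to Weyl sums, and he also bounds digit products by the digits of the frequency.
The Ramanujan series is Heath-Brown's \cite{HB}. Proposition
\ref{prop:trilinear}, our main new estimate, has a qualitative ergodic
counterpart in the description of characteristic factors in \cite{KS}. No
result of these papers or of \cite{HRY} is used in the proofs.

Section \ref{sec:prelim} collects the estimates for primes and for digits.
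Section \ref{sec:three} proves Theorem \ref{thm:three}. Section
\ref{sec:variants} proves Theorem \ref{thm:two} and treats the alternative
ranges of \cite{HRY}. Two elementary computations for the main term are placed
in the appendices.

\section{Preliminaries}\label{sec:prelim}

We may assume that $k$ is large. Implied constants may depend on $b$, $\D$ and
the fixed exponents $A,B,\sigma$. Put
\[
 L:=\log X,\qquad N:=b^{k+2},\qquad \G_N:=N^{-1}\Z/\Z,
\]
so that $4X\le N\ll X$. The symbols $\E_m$ and $\E_n$ denote averages over
$m\in\Z/N\Z$ and $n\in\C_k$. For $f$ on $\Z/N\Z$ and $\theta\in\G_N$, write
\[
 \widehat f(\theta):=\E_mf(m)e(-m\theta),\qquad \|f\|_s^s:=\E_m|f(m)|^s.
\]

\subsection{The height of a frequency}

Let $\|t\|$ be the distance from $t$ to $\Z$. For $\theta\in\R/\Z$, define
\[
 H(\theta):=\min_{q\in\Z_{\ge1}}\bigl(q+N\|q\theta\|\bigr).
\]
This function is even, and for every nonzero integer $c$,
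\begin{equation}\label{eq:height}
 1\le H(\theta)\le2\sqrt N,\qquad
 H(\theta+\theta')\le H(\theta)H(\theta'),\qquad
 H(c\theta)\le|c|H(\theta).
\end{equation}
The bound $2\sqrt N$ is Dirichlet's approximation theorem. If $q,q'$ attain
$H(\theta),H(\theta')$, the other two bounds follow by testing with $qq'$ and
with $q$.

\subsection{Prime exponential sums}

For $X\le Y\le3X$, let
\[
 S(\theta):=\sum_{1\le m<Y}\Lambda(m)e(m\theta),\qquad
 U(\theta):=\sum_{1\le m<Y}e(m\theta)\ll\frac{X}{1+N\|\theta\|}.
\]
Fix $B>0$ and put $Q:=L^B$. If $x\in\Q/\Z$ has order $q$, that is, reduced
denominator $q$, set $\lambda(x):=\mu(q)/\phi(q)$. Let $\F_Q$ be the set of
$x$ of order at most $Q$. Then $\sum_{x\in\F_Q}|\lambda(x)|\le Q$.

We quote two classical estimates \cite[Chs.~25 and 26]{Dav}. Vinogradov's bound
states that
\begin{equation}\label{eq:vin}
 S(\theta)\ll\bigl(Xq^{-1/2}+X^{4/5}+(Xq)^{1/2}\bigr)L^4
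 \qquad\text{if }(a,q)=1,\ |\theta-a/q|\le q^{-2}.
\end{equation}
The Siegel--Walfisz theorem gives
\begin{equation}\label{eq:sw}
 S(\theta)=\lambda(x)U(\theta-x)+O(X/Q)
 \qquad\text{if }x\in\F_Q,\ \|\theta-x\|\le Q/N.
\end{equation}
We also use the elementary bounds $q/\phi(q)\ll\log2q$,
$\sum_{q\le Q}1/\phi(q)\ll L$ and $\sum_{m<Y}\tau(m)^4\ll XL^{15}$, where
$\tau$ is the divisor function.

Our model for $\Lambda$ is the real-valued function
\[
 \Lambda_Q(m):=\sum_{q\le Q}\frac{\mu(q)}{\phi(q)}c_q(m)
 =\sum_{x\in\F_Q}\lambda(x)e(mx).
\]

\begin{lemma}[Approximation by the model]\label{lem:model}
We have $\sum_{1\le m<Y}\Lambda_Q(m)^4\ll XL^{20}$ and, uniformly in $\theta$,
\[
 \sum_{1\le m<Y}\bigl(\Lambda(m)-\Lambda_Q(m)\bigr)e(m\theta)
 \ll XL^4Q^{-1/5}H(\theta)^{-1/5}.
\]
\end{lemma}

\begin{proof}
For squarefree $q$ we have $|c_q(m)|/\phi(q)=1/\phi(q/(q,m))$. Grouping the
terms by $(q,m)$ gives $\Lambda_Q(m)\ll\tau(m)L$, and the first claim follows.

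Write $H=H(\theta)$. Dirichlet's theorem gives a reduced fraction $a/q$ with
$q\le2N/H$ and $|q\theta-a|\le H/(2N)$. The definition of $H$ forces
$q\ge H/2$. Since $H\ll X^{1/2}$, \eqref{eq:vin} yields
\[
 S(\theta)\ll XL^4H^{-2/5}.
\]
Let $x\in\F_Q$ be a point nearest to $\theta$, and let $d$ be its order. Every
other point of $\F_Q$ is at distance at least $1/(2Q^2)$ from $\theta$. As
$\lambda$ is even,
\begin{equation}\label{eq:SQ}
 S_Q(\theta):=\sum_{1\le m<Y}\Lambda_Q(m)e(m\theta)
 =\lambda(x)U(\theta-x)+O(Q^3).
\end{equation}
Since $H\le d(1+N\|\theta-x\|)$ and $|\lambda(x)|\ll L/d$, we get
$S_Q(\theta)\ll XL/H$. Hence $S(\theta)-S_Q(\theta)\ll XL^4H^{-2/5}$, which
suffices if $H\ge Q$.

If $H<Q$, then some point of $\F_Q$, necessarily $x$, lies within $Q/N$ of
$\theta$. Now \eqref{eq:sw} and \eqref{eq:SQ} give
$S(\theta)-S_Q(\theta)\ll X/Q$, which again suffices.
\end{proof}

\subsection{A weighted estimate for the digit transform}

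Let $P(t):=r^{-1}\sum_{a\in\D}e(at)$. If $g$ is the difference of two distinct
digits in $\D$, pairing their terms gives
\begin{equation}\label{eq:P}
 |P(t)|\le1-\frac2r\bigl(1-|\cos\pi gt|\bigr)\le\exp\bigl(-\|gt\|^2/r\bigr).
\end{equation}
Write $n=\sum a_jb^j\in\C_k$ as $n=u+v$, where $u$ collects the terms with $j$
even and $v$ those with $j$ odd. For uniformly random $n$, the parts $u$ and
$v$ are independent. Their transforms $\Phi_0(\theta):=\E_ue(u\theta)$ and
$\Phi_1(\theta):=\E_ve(v\theta)$ are
\[
 \Phi_i(\theta)=\prod_{\substack{0\le j<k\\ j\equiv i\ (\mathrm{mod}\ 2)}}P(b^j\theta).
\]

\begin{lemma}[Weighted digit estimate]\label{lem:digit}
For each $\sigma>0$ there is $\delta=\delta(b,\D,\sigma)>0$ with the following
property. Let $\epsilon>0$, and let $w:\G_N\to[0,\infty)$ satisfy
$\sum_\theta w(\theta)\le1$ and $w\le\epsilon H^{-\sigma}$. Then
\[
 \sum_{\theta\in\G_N}|\Phi_i(c\theta+\xi)|\,w(\theta)\ll\epsilon^\delta,
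\]
uniformly for $i\in\{0,1\}$, $c\in\{\pm1,\pm2\}$ and $\xi\in\G_N$.
\end{lemma}

\begin{proof}
It is enough to find $s=s(b,\D,\sigma)\ge1$ such that
\begin{equation}\label{eq:moment}
 \sum_{\theta\in\G_N:\ H(\theta)\le R}|\Phi_i(c\theta+\xi)|^s\ll R^{\sigma/2}
 \qquad(R\ge1).
\end{equation}
Indeed, summing over dyadic $R$ then gives
$\sum_\theta|\Phi_i(c\theta+\xi)|^sw(\theta)\ll\epsilon$, and H\"older's
inequality proves the lemma with $\delta=1/s$.

\smallskip\noindent\textbf{Step 1: Digit changes give decay.}
Identify $y\in\G_N$ with its base-$b$ expansion $0.y_0y_1\dots y_{k+1}$. For
any string of digits, let $\operatorname{ch}$ count the pairs of adjacent
digits that differ. If $1\le j<k$ and $y_j\ne y_{j+1}$, then
$\|b^jy\|\ge b^{-2}$, and hence $\|b^{j-1}y\|\ge b^{-3}$. One of $j-1,j$ has
the parity of $i$. So at least $(\operatorname{ch}(y)-2)/2$ indices
$j\in[0,k)$ of that parity satisfy $\|b^jy\|\ge b^{-3}$. Fixing $g$ as in
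\eqref{eq:P}, we obtain
\begin{equation}\label{eq:changes}
 |\Phi_i(\theta)|\ll\rho^{2\operatorname{ch}(g\theta)}\quad(\theta\in\G_N),
 \qquad \rho:=\exp\bigl(-1/(4rb^6)\bigr)<1.
\end{equation}

\smallskip\noindent\textbf{Step 2: Few digits determine the frequency.}
Let
\[
 \Omega:=\{g(c\theta+\xi):\theta\in\G_N,\ H(\theta)\le R\},
\]
and let $\ell$ be the least integer with $b^\ell\ge\min(4bR^2,N)$. We claim
that a point of $\Omega$ is determined by its first $\ell$ digits together with
its last $\ell$ digits. The two blocks may overlap.

This is clear if $b^\ell=N$, so assume $b^\ell\ge4bR^2$. If two points of
$\Omega\subset[0,1)$ share both blocks, their difference $\eta$ satisfies
$|\eta|<b^{-\ell}$ and $b^\ell\mid N\eta$. By \eqref{eq:height},
$H(\eta)\le2bR^2\le b^\ell/2$. If $q$ attains $H(\eta)$, then $|q\eta|<1/2$,
and so
\[
 N|\eta|\le N\|q\eta\|\le H(\eta)<b^\ell.
\]
Thus $\eta=0$, proving the claim.

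\smallskip\noindent\textbf{Step 3: Summation.}
The map $\theta\mapsto g(c\theta+\xi)$ is at most $2b$-to-one, and each of the
two blocks of $y$ has at most $\operatorname{ch}(y)$ changes. By
\eqref{eq:changes} and Step 2, the sum in \eqref{eq:moment} is
\[
 \ll\sum_{y\in\Omega}\rho^{2s\operatorname{ch}(y)}
 \le\Bigl(\sum_{z\in\{0,\dots,b-1\}^\ell}\rho^{s\operatorname{ch}(z)}\Bigr)^2
 =b^2\bigl(1+(b-1)\rho^s\bigr)^{2\ell-2}.
\]
Choose $s$ so large that $(1+b\rho^s)^2\le b^{\sigma/4}$. Since
$b^\ell\ll R^2$, this proves \eqref{eq:moment}.
\end{proof}

\subsection{Rational frequencies}

Non-resonance enters only through the following lemma, which is proved in
Appendix \ref{app:rational}.

\begin{lemma}[Digit averages at rational frequencies]\label{lem:rational}
Let $\omega:[0,1]\to[0,1]$ be $2$-Lipschitz, and let $t\in\Q/\Z$ have
squarefree order $q$. If $\D$ is non-resonant, then for some
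$c_0=c_0(b,\D)>0$,
\[
 \E_n\,\omega(n/X)e(nt)
 =\mathbf 1_{q\mid b}\,P(t)\,\E\omega(Z)
 +O\bigl(\exp(-c_0k/\log2q)\bigr).
\]
\end{lemma}

\section{Three-term progressions in primes}\label{sec:three}

For $f_0,f_1,f_2:\Z/N\Z\to\R$, define
\[
 T(f_0,f_1,f_2):=\E_m\E_n\,f_0(m)f_1(m+n)f_2(m+2n).
\]

\subsection{A trilinear estimate}

\begin{proposition}[Fourier control of the count]\label{prop:trilinear}
There is $\delta=\delta(b,\D)>0$ with the following property. If
$\|f_0\|_4,\|f_1\|_4,\|f_2\|_4\le1$, and if
$|\widehat f_j|\le\epsilon H^{-1/5}$ on $\G_N$ for some $j$, then
\[
 T(f_0,f_1,f_2)\ll\epsilon^\delta.
\]
\end{proposition}

\begin{proof}
Write $T=T(f_0,f_1,f_2)$, $f=f_j$ and $\{h,i,j\}=\{0,1,2\}$. Put $\alpha=i-h$
and $\beta=j-h$, so that $\beta$ and $\beta-\alpha$ lie in $\{\pm1,\pm2\}$.
Translating $m$ and writing $n=u+v$, we have
\[
 T=\E_{m,u}\,f_h(m)\,\E_v\,f_i(m+\alpha u+\alpha v)f(m+\beta u+\beta v).
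\]
Let $v'$ be an independent copy of $v$, and set
\[
 G_{v,v'}(m):=f_i(m+\alpha v)f_i(m+\alpha v'),\qquad
 F_{v,v'}(m):=f(m+\beta v)f(m+\beta v').
\]
Both functions have $L^2$ norm at most $1$. Cauchy--Schwarz in $(m,u)$ gives
\begin{align*}
 T^2&\le\E_{v,v'}\E_{m,u}\,G_{v,v'}(m+\alpha u)F_{v,v'}(m+\beta u)\\
 &=\E_{v,v'}\sum_{\theta\in\G_N}
 \widehat G_{v,v'}(-\theta)\widehat F_{v,v'}(\theta)\,
 \Phi_0((\beta-\alpha)\theta).
\end{align*}
By Cauchy--Schwarz in $(v,v',\theta)$, Parseval's identity and $|\Phi_0|\le1$,
\begin{equation}\label{eq:T4}
 T^4\le\sum_{\theta\in\G_N}|\Phi_0((\beta-\alpha)\theta)|\,W(\theta),
 \qquad W(\theta):=\E_{v,v'}|\widehat F_{v,v'}(\theta)|^2.
\end{equation}
Parseval's identity also gives $\sum_\theta W(\theta)\le1$. To apply Lemma
\ref{lem:digit} we need a pointwise bound for $W$, and the same lemma provides
one.

Fix $\theta$ and put $\psi(\xi):=\widehat f(\xi)\widehat f(\theta-\xi)$. Then
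\[
 \widehat F_{v,v'}(\theta)
 =e(\beta v'\theta)\sum_{\xi\in\G_N}\psi(\xi)\,e(\beta(v-v')\xi),
\]
and therefore
\[
 W(\theta)=\sum_{\xi,\xi'\in\G_N}\psi(\xi)\overline{\psi(\xi')}\,
 |\Phi_1(\beta\xi-\beta\xi')|^2.
\]
We have $\sum_\xi|\psi(\xi)|\le\|f\|_2^2\le1$. By \eqref{eq:height}, the
product $H(\xi)H(\theta-\xi)$ is at least $H(\theta)$ and at least $H(\xi)$.
Thus
\[
 |\psi(\xi)|\le\epsilon^2H(\theta)^{-1/10}H(\xi)^{-1/10}.
\]
For each $\xi'$, apply Lemma \ref{lem:digit} to the sum over $\xi$, with
$w=|\psi|$ and $\sigma=1/10$. Summing over $\xi'$ gives
\[
 W(\theta)\ll\epsilon^{2\delta_1}H(\theta)^{-\delta_1/10}
\]
for some $\delta_1=\delta_1(b,\D)>0$. Now apply Lemma \ref{lem:digit} to
\eqref{eq:T4}, with $w=W$ and $\sigma=\delta_1/10$. We get
$T^4\ll\epsilon^{2\delta_1\delta_2}$ for some $\delta_2=\delta_2(b,\D)>0$.
\end{proof}

\subsection{Evaluation of the main term}

The model produces the following singular series, which is evaluated in
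Appendix \ref{app:local}.

\begin{lemma}[The three-prime local factor]\label{lem:local}
For every integer $a$,
\[
 \sum_{\substack{x,y,z\in\F_Q\\ x+y+z=0,\ bx=bz}}
 \lambda(x)\lambda(y)\lambda(z)\,e(a(z-x))
 =\mathfrak S_b^{(3)}(a)+O(Q^{-1/2}).
\]
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:three}]
\textbf{Passage to the model.}
Regard $f:=\Lambda\mathbf 1_{[1,X)}$, $f^\sharp:=\Lambda_Q\mathbf 1_{[1,X)}$
and $f^\flat:=f-f^\sharp$ as functions on $\Z/N\Z$. Since $m+2n<N$ whenever
$m,n<X$, we have $T_k^{(3)}=N|\C_k|\,T(f,f,f)$. Moreover,
\[
 T(f,f,f)-T(f^\sharp,f^\sharp,f^\sharp)
 =T(f^\flat,f,f)+T(f^\sharp,f^\flat,f)+T(f^\sharp,f^\sharp,f^\flat).
\]
By Lemma \ref{lem:model}, all three functions have $L^4$ norm $O(L^5)$, and
$\widehat{f^\flat}\ll L^4Q^{-1/5}H^{-1/5}$. After rescaling, Proposition
\ref{prop:trilinear} bounds the right-hand side by $O(L^{15}Q^{-\delta/5})$.
As $\delta$ does not depend on $B$, we can fix $B\ge2A$ so large that this is
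$O(L^{-A})$.

\smallskip\noindent\textbf{The model count.}
Expanding the three copies of $\Lambda_Q$ gives
\[
 N\,T(f^\sharp,f^\sharp,f^\sharp)
 =\sum_{x,y,z\in\F_Q}\lambda(x)\lambda(y)\lambda(z)\,
 \E_n\,e(n(y+2z))\sum_{1\le m<X-2n}e(m(x+y+z)).
\]
If $x+y+z\ne0$, then $\|x+y+z\|\ge Q^{-3}$ and the sum over $m$ is $O(Q^3)$.
Otherwise $y+2z=z-x$ and the sum over $m$ is $X\omega(n/X)+O(1)$, where
$\omega(t):=(1-2t)_+$. Hence
\[
 \frac NX\,T(f^\sharp,f^\sharp,f^\sharp)
 =\sum_{\substack{x,y,z\in\F_Q\\x+y+z=0}}\lambda(x)\lambda(y)\lambda(z)\,
 \E_n\,\omega(n/X)e(n(z-x))+O(Q^6/X).
\]
In each nonzero term, $z-x$ has squarefree order at most $Q^2$. By Lemma
\ref{lem:rational}, we may replace the average over $n$ by
$\kappa_{b,\D}\mathbf 1_{bx=bz}P(z-x)$, with total error
\[
 \ll Q^3\exp\bigl(-c_0k/\log(2Q^2)\bigr)\ll L^{-A}.
\]
Lemma \ref{lem:local}, averaged over $a\in\D$, shows that the resulting sum is
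$\kappa_{b,\D}\overline{\mathfrak S}^{(3)}_{b,\D}+O(Q^{-1/2})$. Since
$Q^{-1/2}\le L^{-A}$, the asymptotic formula follows.

\smallskip\noindent\textbf{Positivity.}
The least point of the support of $Z$ is $\min\D/(b-1)$, so $\kappa_{b,\D}>0$
exactly when $\min\D<(b-1)/2$. The product $\mathfrak S_b^{(3)}(a)$ in
\eqref{eq:local} is nonnegative, and it vanishes exactly when $\nu_p(a)=p$ for
some $p\mid b$. The equation $\nu_p(a)=p$ means that $p\in\{2,3\}$ and
$p\nmid a$. Thus $\mathfrak S_b^{(3)}(a)>0$ exactly when $\gcd(b,6)\mid a$.
\end{proof}

\section{Prime pairs and alternative ranges}\label{sec:variants}

\begin{proof}[Proof of Theorem \ref{thm:two}]
With $f$ and $f^\sharp$ as above, $T_k^{(2)}=N|\C_k|\,T(f,f,1)$. For large $B$,
Proposition \ref{prop:trilinear} again gives
$T(f,f,1)=T(f^\sharp,f^\sharp,1)+O(L^{-A})$. Expand $\Lambda_Q$, sum over $m$,
and apply Lemma \ref{lem:rational} with $\omega(t)=1-t$. This gives
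\begin{align*}
 \frac NX\,T(f^\sharp,f^\sharp,1)
 &=\sum_{y\in\F_Q}\lambda(y)^2\,\E_n(1-n/X)e(ny)+O(Q^4/X)\\
 &=(1-\E Z)\sum_{by=0}\lambda(y)^2P(y)+O(L^{-A}).
\end{align*}
The last sum is $\overline{\mathfrak S}^{(2)}_{b,\D}$, and
$\E Z=\sum_{a\in\D}a/((b-1)r)<1$. Finally,
\[
 \mathfrak S_b^{(2)}(a)=\prod_{p\mid b}\Bigl(1+\frac{c_p(a)}{(p-1)^2}\Bigr)
\]
is nonnegative, and it vanishes exactly when $b$ is even and $a$ is odd.
\end{proof}

Let $T^{(j)}_{k,\mathrm{alt}}$ be defined like $T_k^{(j)}$, but with $m$
running over all of $[1,X)$.

\begin{theorem}[Alternative ranges]
If $\D$ is non-resonant, then for $j\in\{2,3\}$ and each $A>0$,
\[
 T^{(j)}_{k,\mathrm{alt}}=\overline{\mathfrak S}^{(j)}_{b,\D}\,X|\C_k|
 +O_{b,\D,A}\bigl(X|\C_k|(\log X)^{-A}\bigr).
\]
\end{theorem}

\begin{proof}
In the two preceding proofs, truncate the copies of $\Lambda$ and $\Lambda_Q$
evaluated at $m+in$ to $[1,(i+1)X)$. Lemma \ref{lem:model} covers these lengths,
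so the passage to the model is unchanged. In the model count, $m$ now runs over
$[1,X)$ for every $n$, so the weight is $\omega=1$.
\end{proof}

\appendix

\section{Digit averages at rational frequencies}\label{app:rational}

The decay argument below is the standard one; compare \cite[Lemma~5.4]{May} and
\cite[Appendix~A]{HRY}.

\begin{proof}[Proof of Lemma \ref{lem:rational}]
Write $n=n'+n''$, where $n'$ collects the digits in positions $j<k/2$. The two
parts are independent and $n'\ll X^{1/2}$, so
\[
 \E_n\,\omega(n/X)e(nt)
 =\Bigl(\prod_{0\le j<k/2}P(b^jt)\Bigr)\,\E\,\omega(n''/X)e(n''t)+O(X^{-1/2}).
\]
If $q\mid b$, the product equals $P(t)$ and $e(n''t)=1$. Also, $n''/X$ is
distributed as the sum of the first $\lfloor k/2\rfloor$ terms of $Z$. Hence
$\E\omega(n''/X)=\E\omega(Z)+O(X^{-1/2})$, as required.

If $q\nmid b$, then the squarefree number $q$ has a prime factor $p\nmid b$. By
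non-resonance, some difference $g$ of two digits is not divisible by $p$. Thus
$\|gb^jt\|\ge1/q$ for all $j\ge0$. Since $\|by\|=b\|y\|$ whenever
$\|y\|\le1/(2b)$, any $\lceil\log_bq\rceil+1$ consecutive indices include one
with $\|gb^jt\|>1/(2b)$. By \eqref{eq:P}, the product is
$O(\exp(-c_0k/\log2q))$.
\end{proof}

\section{The three-prime local factor as an Euler product}\label{app:local}

\begin{proof}[Proof of Lemma \ref{lem:local}]
Consider all triples in $(\Q/\Z)^3$ with $x+y+z=0$ and $bx=bz$. Each has a
common value $t:=2bx=2bz=-by$, and each $t$ arises from at most $2b^2$ triples.
If $t$ has order $q$, then the orders of $x,y,z$ lie in $[q,2bq]$, so
$\lambda(x)\lambda(y)\lambda(z)\ll q^{-5/2}$. At most $q$ values of $t$ have
order $q$. The sum over all triples therefore converges absolutely, and the
triples outside $\F_Q^3$ contribute
\[
 \ll\sum_{q>Q/(2b)}q^{-3/2}\ll Q^{-1/2}.
\]

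Only points of squarefree order contribute. By the Chinese remainder theorem,
the complete sum is the product over primes $p$ of the same sum restricted to
$x,y,z\in p^{-1}\Z/\Z$.

If $p\nmid b$, the conditions say that $z=x$ and $y=-2x$. The factor is then
$\sum_x\lambda(x)^2\lambda(2x)=\gamma_p$.

If $p\mid b$, the condition $bx=bz$ is automatic. We have $z-x=y+2z$ and
\[
 \sum_{x\in p^{-1}\Z/\Z}\lambda(x)e(mx)=\frac p{p-1}\mathbf 1_{p\nmid m}.
\]
By orthogonality, the factor is
\[
 \frac1p\sum_{m\bmod p}\ \prod_{i=0}^2\frac p{p-1}\mathbf 1_{p\nmid m+ia}
 =\frac{p^2(p-\nu_p(a))}{(p-1)^3}.
\]
These are the factors in \eqref{eq:local}.
\end{proof}

\end{document}
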